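\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\LL}{\mathscr L}
\newcommand{\SSS}{\mathscr S}
\newcommand{\muu}{\boldsymbol\mu}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{claim}[subsection]{Claim}
\theoremstyle{definition}
\newtheorem{de}[subsection]{}
\renewcommand\labelenumi{{\rm(\roman{enumi})}}

\title[The base of a $\QQ$-conic bundle]{The base of a $\QQ$-conic bundle\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

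\begin{document}

\begin{abstract}
Let $f:X\to Z$ be a contraction with one-dimensional fibers from a terminal
threefold such that $-K_X$ is $f$-ample. Iskovskikh's conjecture, which is a
theorem over $\mathbb C$, says that $Z$ has only Du Val singularities. We prove
it in positive and mixed characteristic for perfect residue fields of
characteristic $\ne2$, and we show that it is false in characteristic $2$. The
proof does not use the classification of terminal singularities.
\end{abstract}
\maketitle

\section{Introduction}

Let $Z$ be a normal excellent two-dimensional scheme with a dualizing complex,
for instance a surface over a field or an arithmetic surface. By a
\emph{conic contraction} we mean a projective morphism $f:X\to Z$ from a normal
scheme such that $f_*\OO_X=\OO_Z$, all fibers are one-dimensional, and $-K_X$ is
$\QQ$-Cartier and $f$-ample. It is a \emph{$\QQ$-conic bundle} if $X$ is terminal.
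Every terminal threefold Mori fiber space over a surface is of this kind.

In connection with the rationality problem, Iskovskikh conjectured that the base
of a $\QQ$-conic bundle has only Du Val singularities (see \cite{Isk}). Over
$\mathbb C$, Mori and Prokhorov proved this and showed that the singularities are
of type $\mathrm A$ \cite[Th.~1.2.7]{MP}. Their proof rests on the classification
of terminal singularities. Han, Jiang and Luo proved Shokurov's conjecture that
$Z$ is $\frac12$-lc when $X$ is canonical, again over $\mathbb C$ (see also
\cite{Chen}). They raised the problem of proving Iskovskikh's conjecture without
the classification \cite[Rem.~1.9]{HJL}.

In characteristic $p$ it is known that $Z$ is smooth if $X$ is smooth
\cite[4.11.2]{Kol91}, and that $Z$ has rational singularities if $X$ is klt and
$p>5$ \cite{Ber}. Canonical bundle formulas are available under additional
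hypotheses on the generic fiber \cite{Wit,Ben,Jiang}. On the other hand, for
$p=2,3$ there are klt Mori fiber spaces whose base is not klt \cite{Tan20}.

In this paper we determine the characteristics in which the two conjectures hold
for threefolds. Fix a point $o\in Z$ of codimension two whose residue field is
perfect of characteristic $p\ge0$.

\begin{theorem}\label{main}
Let $f:X\to Z$ be a $\QQ$-conic bundle and assume that $p\neq2$.
\begin{enumerate}
\item The point $o\in Z$ is regular or Du Val.
\item If $\OO_{Z,o}$ is singular and contains a field, then it is of type
$\mathrm A$, unless $p=3$ and it is of type $\mathrm E$, or $p=5$ and it is of
type $\mathrm E_8$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main-can}
Let $f:X\to Z$ be a conic contraction with $X$ canonical and assume that
$p\ne2,3$. Then $o\in Z$ is log terminal and all its discrepancies are
$\ge-1/2$.
\end{theorem}

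\begin{theorem}\label{main-ex}
Over an algebraically closed field of characteristic $p$ there are conic
contractions $X\to Z$ with $X$ $\QQ$-factorial and $\rho(X/Z)=1$ of each of the
following kinds:
\begin{enumerate}
\item $p=2$, $X$ is terminal, $Z$ is not log canonical;
\item $p=3$, $X$ is canonical, $Z$ is not log terminal;
\item $p=3$ \textup(resp.\ $5$\textup), $X$ is terminal, $Z$ has a point of type
$\mathrm E_6$ \textup(resp.\ $\mathrm E_8$\textup).
\end{enumerate}
\end{theorem}

The case $p=0$ of Theorem \ref{main} gives a proof of the theorem of Mori and
Prokhorov which uses no classification of threefold singularities. We do not
decide whether $\mathrm E_7$ and $\mathrm E_8$ occur for $p=3$.

The main tool is an inequality on partial resolutions of $Z$, Theorem
\ref{tech}, which is proved in \S\ref{sec-proof}. After that the argument is
divided according to the singularity $o\in Z$:
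\begin{center}
\begin{tabular}{c|c|c|c|c}
$o\in Z$&klt&not klt&not klt, $p=3$&type $\mathrm D$ or $\mathrm E$\\
\hline
Sect.&\S\ref{sec-klt}&\S\ref{sec-nonklt}&\S\ref{sec-3}&\S\ref{sec-DE}
\end{tabular}
\end{center}
The examples are constructed in the appendix.

\section{Notation and the technical theorem}

\begin{de}{\bf Set-up.}\label{setup}
Until the appendix, $f:X\to Z$ is a conic contraction, $X$ is canonical, and
$p\ne2$. We replace $Z$ by the spectrum of the completed strict henselization
of $\OO_{Z,o}$. This base change is regular and $X$ has a resolution \cite{CP},
so neither the hypotheses nor the conclusions are affected. Thus $Z$ is
complete local with algebraically closed residue field $k$.

Let $F$ be the function field of $Z$. The generic fiber $Q$ of $f$ is a regular
conic over $F$ \cite[10.6]{Kol13}, hence a smooth one. A \emph{model} is a
normal surface $Z'$ with a projective birational morphism to $Z$. A
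non-exceptional irreducible curve on $Z'$ is finite over $Z$, so it is the
spectrum of a complete local domain with residue field $k$. The discrepancy of
a divisor $S$ over $X$ is denoted by $a(S,X)$.
\end{de}

\begin{de}{\bf Toric points.}\label{toric}
A closed point $z$ of a model $Z'$ is \emph{toric with branches} $E$, $E'$ if,
on its minimal resolution, the proper transforms of the curves $E$, $E'$ and
the exceptional curves $C_i\simeq\PP^1$ form a simple normal crossing chain
$E,C_1,\dots,C_l,E'$ with $l\ge0$. Its \emph{index} is $n=\det(-C_i\cdot C_j)$.

We use the following standard facts (see \cite{Lip}, \cite[\S3.3]{Kol13}). The
local class group is cyclic of order $n$ and is generated by either branch, and
$(E\cdot E')_z=1/n$. Let $M_0\subset\ZZ E+\ZZ E'$ be the subgroup of divisors
which are principal at $z$. Every primitive element of the dual lattice of
$M_0$ which is positive on $E$ and $E'$ is of the form $\ord_C$, where $C$ is
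one of the $C_i$ or is obtained by blowing up nodes of the chain. For such a
curve $a(C,Z')+1=\ord_C(E+E')$.
\end{de}

\begin{de}\label{dlt}
Let $Z'$ be a model with reduced exceptional divisor $\Xi$ such that $(Z',\Xi)$
is dlt. Let $E$ be a component of $\Xi$. It is a smooth projective curve, and
every closed point $z\in E$ is toric with $E$ as one branch. If $z$ lies on a
second component of $\Xi$, then $z$ is regular; we take this component for $E'$
and put $n_z:=\infty$. Otherwise $n_z$ denotes the index of $z$. Put
\begin{align*}
d(E)&:=(K_{Z'}+\Xi)\cdot E=2g(E)-2+\sum_{z\in E}\Bigl(1-\frac1{n_z}\Bigr),\\
\delta(E)&:=d(E)+\sum_{n_z<\infty,\ p\mid n_z}\frac1{n_z}.
\end{align*}
\end{de}

\begin{theorem}\label{tech}
In the notation of \textup{\ref{setup}} and \textup{\ref{dlt}} there is a
$\QQ$-divisor $\Lambda=\sum_E(1+b_E)E$ supported on $\Xi$ such that every
component $E$ satisfies one of the following conditions, where $S$ is some
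exceptional divisor over $X$ depending on $E$.
\begin{itemize}
\item[\rm(t)] $d(E)-\Lambda\cdot E\le0$ and $a(S,X)\le b_E+1/2$.
\item[\rm(w)] $p>0$, $\ 0<d(E)-\Lambda\cdot E\le\delta(E)/p$, and $a(S,X)=b_E$.
\end{itemize}
\end{theorem}

We call $E$ \emph{tame} in the first case and \emph{wild} in the second.

\section{Preliminary results}

\begin{de}{\bf Conics.}\label{conics}
Let $Q$ be a smooth conic over a field $L$ of characteristic $\neq2$. Put
$R_m:=H^0(Q,T_Q^{\otimes m})$ and $R:=\bigoplus R_m$, and let $W:=R_1$ be the
Lie algebra of vector fields. For a basis $e_0,e_1,e_2$ of $W$ write, with
indices modulo $3$,
\[
[e_{i+1},e_{i+2}]=\sum_ja_{ij}e_j,\qquad
\Theta:=\sum a_{ij}e_ie_j\in\Sym^2W,\qquad \Delta:=\det(a_{ij}).
\]
A change of basis with determinant $g$ multiplies $\Theta$ and $\Delta$ by $g$.

If $Q\simeq\PP^1$ with coordinate $x$, put $\partial:=x\,d/dx$. For the
\emph{standard basis} $\partial$, $x\partial$, $x^{-1}\partial$ we have
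$\Theta=2(e_1e_2-e_0^2)$ and $\Delta=2$. It follows that for any conic and any
basis the matrix $(a_{ij})$ is symmetric and invertible, and
$R=L[e_0,e_1,e_2]/(\Theta)$. Moreover, the bilinear form on $W$ given by
\begin{equation}\label{gram}
\bigl(\langle e_i,e_j\rangle\bigr)=\tfrac12\Delta\cdot(a_{ij})^{-1}
\end{equation}
does not depend on the basis. Note that the $\langle e_i,e_j\rangle$ are
polynomials in the $a_{ij}$ over $\ZZ[1/2]$.

Write $x=y_1/y_2$ and let $V=Ly_1\oplus Ly_2$, with the skew form
$y_1\wedge y_2=1$. We identify $R_m$ with $\Sym^{2m}V$ by
$x^j\partial^m=y_1^{m+j}y_2^{m-j}$. The identification is the same for all
unimodular bases of $V$, and
$\langle\ell^2,\ell'^2\rangle=(\ell\wedge\ell')^2$ for $\ell,\ell'\in V$.
\end{de}

\begin{de}{\bf Gauss valuations.}\label{gauss}
Let $v$ be a $\QQ$-valued valuation of the algebraic closure $\bar L$ with
$v(2)=0$. A coordinate $x$ and a number $r\in\QQ$ define the valuation
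\[
\nu_{x,r}\Bigl(\sum c_jx^j\partial^m\Bigr):=\min_j\,(v(c_j)+jr)
\]
of $R\otimes\bar L$. It extends to $\Sym V\otimes\bar L$, with weights $r/2$ and
$-r/2$ on $y_1$ and $y_2$. Clearly,
\begin{equation}\label{wedge}
v(\ell\wedge\ell')\ge\nu_{x,r}(\ell)+\nu_{x,r}(\ell').
\end{equation}
Given a basis $e_i$, put
$\psi(\ell):=\min_iv(\langle e_i,\ell^2\rangle)-v(\Delta)/2$. By \eqref{gram},
\[
\langle w,w'\rangle=\frac2\Delta\sum a_{ij}\langle e_i,w\rangle\langle e_j,w'\rangle .
\]
Hence, if all the $a_{ij}$ are $v$-integral, then
\begin{equation}\label{wedge-psi}
2v(\ell\wedge\ell')\ge\psi(\ell)+\psi(\ell').
\end{equation}
\end{de}

\begin{lemma}\label{dom}
Assume that $Q\simeq\PP^1_L$. Let finitely many $w_i\in W$ and $\rho_i\in\QQ$
satisfy $v(\langle w_i,w_j\rangle)\ge\rho_i+\rho_j$ for all $i,j$.
\begin{enumerate}
\item If $v(L^*)=\ZZ$ and all $\rho_i\in\frac1n\ZZ$, then there are a coordinate
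$x$ over $L$ and $r\in\frac1n\ZZ$ such that $\nu_{x,r}(w_i)\ge\rho_i$ for all $i$.
\item Let $x$ be a coordinate. If the $w_i$ form a basis and each of them lies
in $L\partial$ or in $Lx\partial+Lx^{-1}\partial$, then there is $r\in\QQ$ such
that $\nu_{x,r}(w_i)\ge\rho_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Identify $W$ with $\mathfrak{sl}(V)$. Then
$ww'+w'w=-\langle w,w'\rangle$. For a set of indices $J$ let $w_J$ be the
ordered product of the $w_i$, $i\in J$, and let $\rho_J$ be the sum of the
corresponding $\rho_i$. For $\lambda\in\frac1n\ZZ$ let $V_\lambda\subset V$ be
the lattice over the valuation ring generated by all $c\,w_Jy_1$ and
$c\,w_Jy_2$ with $v(c)+\rho_J\ge\lambda$. The above relation gives
$w_iV_\lambda\subset V_{\lambda+\rho_i}$.

The $V_\lambda$ form a decreasing chain with $V_{\lambda+1}=\pi V_\lambda$,
where $\pi$ is a uniformizer. So there are a basis $y_1',y_2'$ and numbers
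$\mu_1,\mu_2\in\frac1n\ZZ$ such that
\[
V_\lambda=\{c_1y_1'+c_2y_2'\mid v(c_1)+\mu_1\ge\lambda,\ v(c_2)+\mu_2\ge\lambda\}.
\]
Take $x=y_1'/y_2'$ and $r=\mu_1-\mu_2$.

(ii) For $w_i\in L\partial$ the inequality holds with any $r$. Write the other
$w_i$ as $\alpha_ix\partial+\beta_ix^{-1}\partial$, so that
$\langle w_i,w_j\rangle=\alpha_i\beta_j+\alpha_j\beta_i$. Apply Gauss' lemma to
$(\sum\alpha_i\xi_i)(\sum\beta_i\xi_i)$, where the variable $\xi_i$ has weight
$-\rho_i$. We get
$\min(v(\alpha_i)-\rho_i)+\min(v(\beta_i)-\rho_i)\ge0$. Take
$r=\min(v(\beta_i)-\rho_i)$.
\end{proof}

\begin{lemma}\label{ext}
Let $B\ni1/2$ be a normal noetherian domain with fraction field $L$, and let
$e_i$ be a basis of $W$ with all $a_{ij}\in B$. Let $0\ne s\in R_m$. Assume that
for every prime $\mathfrak p$ of height one, $s$ is represented by a form in the
$e_i$ with coefficients in $B_{\mathfrak p}$.
\begin{enumerate}
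\item Let $v$ be a valuation of $\bar L$, of any rank, which is non-negative on
$B$, and let $c$ be an entry $a_{ij}$ of least value. Then $s$ is represented
by a form in the $e_i/c$ with $v$-integral coefficients.
\item Write $s=\ell_1\cdots\ell_{2m}$ over $\bar L$. Then
\[
\Delta^{-m}\prod_{j=1}^{2m}\Bigl(\sum_i\langle e_i,\ell_j^2\rangle\,\xi_i\Bigr)
\in B[\xi_0,\xi_1,\xi_2].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $2$ is a unit, after a change of basis from $\mathrm{GL}_3(\ZZ)$ we
have $v(a_{00})=v(c)$. Division by $\Theta$ with respect to $e_0$ gives a unique
expression $a_{00}^ms=A+e_0A'$, where $A$ and $A'$ are forms in $e_1,e_2$. The
division can be carried out over each $B_{\mathfrak p}$. Hence the coefficients
of $A$ and $A'$ lie in $\bigcap B_{\mathfrak p}=B$.

(ii) Consider the resultant of three ternary forms in $e_0,e_1,e_2$: the form
$\Theta$, a representative of $s$, and $\sum\xi_ie_i$. It does not depend on the
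representative. So its coefficients lie in every $B_{\mathfrak p}$, hence in
$B$. For a standard basis over $\bar L$ it equals, up to a sign and a power of
$2$, the resultant of the binary forms $s$ and $\sum\xi_ie_i$, and so does the
polynomial in (ii). Regard both expressions as functions of the vector
$\sum\xi_ie_i\in W$. A change of basis with determinant $g$ multiplies each of
them by $g^{-m}$. So they agree, up to a unit of $\ZZ[1/2]$, for every basis.
\end{proof}

\begin{de}
Now let $L=F$. A \emph{norm} on $W$ at a curve $P$ of a model is a function of
the form $\nu_P(\sum c_iw_i)=\min(\ord_Pc_i+\rho_i)$, where $w_i$ is a basis
and $\rho_i\in\QQ$. We say that such a basis \emph{splits} $\nu_P$.
\end{de}

\begin{lemma}\label{split}
Let $z$ be a toric point with branches $E$, $E'$, and let a norm $\nu_P$ be
given at every curve $P\ni z$. Assume that $\nu_P$ is integer-valued for
$P\ne E,E'$, and that for almost all $P$ it is defined by one fixed basis with
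$\rho_i=0$. Then there are a basis $w_i$ splitting all the $\nu_P$ and
$\QQ$-divisors $D_i$ supported on $E\cup E'$ such that $\nu_P(w_i)=\ord_PD_i$.
\end{lemma}

\begin{proof}
Let $A$ be the local ring of $z$ and let $n$ be the index. Choose $N$ such that
$N\nu_E$ and $N\nu_{E'}$ are integer-valued. For
$D\in M:=\frac1N(\ZZ E+\ZZ E')$ put
\begin{align*}
A_D&:=\{c\in F\mid\ord_Pc+\ord_PD\ge0\text{ for all }P\ni z\},\\
W_D&:=\{w\in W\mid\nu_P(w)+\ord_PD\ge0\text{ for all }P\ni z\}.
\end{align*}
These are finite reflexive $A$-modules, so they have depth two. A multiplicative
choice of equations for the divisors in $M_0$ defines a ring
$A':=\bigoplus_{D\in M/M_0}A_D$ of rank $nN^2$ over $A$ and an $A'$-module
$W':=\bigoplus_{D\in M/M_0}W_D$.

Let $t$ and $u$ be the elements $1\in A_{E/N}$ and $1\in A_{E'/N}$. Then
$t^{nN}$ and $u^{nN}$ are equations of $nE$ and $nE'$. Since $A'$ has depth two,
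\[
(nN)^2\operatorname{length}A'/(t,u)=\operatorname{length}A'/(t^{nN},u^{nN})
=nN^2\,(nE\cdot nE')_z=(nN)^2.
\]
So $A'$ is a regular local ring with parameters $t,u$. Therefore $W'$ is free,
and it has a homogeneous basis $w_i\in W_{-D_i}$. Thus
$W_D=\bigoplus A_{D+D_i}w_i$ for all $D\in M$. Localizing at $P$ we get the
assertion.
\end{proof}

\section{Proof of the technical theorem}\label{sec-proof}

\begin{de}\label{sections}
Fix a rational section $\theta\neq0$ of $\omega_Z$ and put $K_{Z'}:=\dv\theta$ on
every model. Choose $m>0$ such that $-mK_X$ is Cartier and is generated by
finitely many non-zero global sections $\tau_i$. Let $\SSS\subset R_m$ be the set
of the products $\tau_i\theta^m$. For a valuation $\nu$ we write
$\nu(\SSS):=\min_{s\in\SSS}\nu(s)$.
\end{de}

\begin{lemma}\label{codim1}
For every curve $P\subset Z$ there is an $\OO_{Z,P}$-lattice $\LL_P\subset W$
with the following properties.
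\begin{enumerate}
\item $\LL_P$ is closed under the bracket. For almost all $P$ it is spanned by
one fixed basis.
\item If $\pi$ is a uniformizer at $P$ and $s\in\SSS$, then
$\pi^{-m\ord_P\theta}s$ lies in the image of $\Sym^m\LL_P$.
\item If $-2\langle w,w\rangle$ reduces to a non-zero square in the residue
field of $\OO_{Z,P}$ for some $w\in\LL_P$, then $\Delta$ is a unit for a basis
of $\LL_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the minimal resolution of the surface $X\times_Z\Spec\OO_{Z,P}$ and
contract $(-1)$-curves in the closed fiber as long as possible. We get a regular
surface $Y$ on which the $\tau_i$ are regular sections of $-mK_Y$. Since $K_Y$
has degree $-2$ on the fibers, the closed fiber is irreducible, say $lC$. By
adjunction $-2/l=-2\chi(\OO_C)$, so $l=1$ and $C$ is an integral conic
\cite[10.6]{Kol13}. Hence $-K_Y$ embeds $Y$ into $\PP^2$ over $\OO_{Z,P}$ as a
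conic $\sum a_iX_i^2=0$.

Let $\LL_P$ be the module of sections of the relative anticanonical sheaf of
$Y$. Then (ii) holds. Up to a common unit, the section $X_i$ is the vector field
\[
a_{i+1}X_{i+1}\,\partial/\partial X_{i+2}-a_{i+2}X_{i+2}\,\partial/\partial X_{i+1}.
\]
So $\LL_P$ is closed under the bracket and $\Theta$ is the equation of $Y$. The
rest of (i) holds because $f$ is smooth over a dense open set. Finally, in (iii)
the element $-2\langle w,w\rangle$ is the discriminant of the restriction of
$\Theta$ to the line $w=0$, by \eqref{gram}. So $C$ has two distinct rational
points, and an integral conic with this property is smooth.
\end{proof}

\begin{lemma}\label{disc}
Let $C$ be an exceptional curve on a model $Z'$ and let $F^{\mathrm{sh}}$ be the
fraction field of the strict henselization of $\OO_{Z',C}$. Then
$Q\simeq\PP^1$ over $F^{\mathrm{sh}}$. For every coordinate $x$ over
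$F^{\mathrm{sh}}$ and every $r\in\QQ$ there is an exceptional divisor $S$ over
$X$ such that
\[
a(S,X)\le\ord_C\theta-\tfrac1m\,\nu_{x,r}(\SSS)+\dist(r,\ZZ),
\]
with equality if $r\in\ZZ$.
\end{lemma}

\begin{proof}
Two coefficients of a diagonal equation of $Q$ have orders of the same parity,
and all units are squares. So $Q$ has a point over $F^{\mathrm{sh}}$.

The slopes of the function $r\mapsto\nu_{x,r}(\SSS)$ lie in $[-m,m]$. So we may
assume that $r\in\ZZ$ and, after rescaling $x$, that $r=0$. The coordinate $x$ is
defined over the fraction field of a discrete valuation ring $\OO'$ which is
essentially \'etale over $\OO_{Z',C}$. The local ring of $\PP^1_{\OO'}$ along its
closed fiber is then essentially \'etale over its intersection with the function
field of $X$. The residue field of this intersection has transcendence degree
two over $k$, so it is the local ring of a divisor $S$ over $X$. This divisor is
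exceptional because $f^{-1}(o)$ is a curve.

The form $\theta\otimes dx$ has order $\ord_C\theta$ along the closed fiber. So
the order of the anticanonical form $\tau_i$ along $S$ is
$\nu_{x,0}(\tau_i\theta^m)-m\ord_C\theta$. Since the $\tau_i$ generate
$\OO_X(-mK_X)$, the least of these orders is $-m\,a(S,X)$.
\end{proof}

\begin{de}{\bf Norms at the exceptional curves.}\label{choice}
Let $Z'$ and $E$ be as in \ref{dlt}. Put $v:=\ord_E$ and $\kappa:=k(E)$. Let
$\pi\in F$ be a uniformizer and let $F^{\mathrm h}$ be the henselization of $F$
at $v$. We choose a Gauss valuation $\nu_E=\nu_{x,r}$ of one of the following
two kinds. (The method is that of Koll\'ar's semistable models \cite{Kol97}.)
\begin{itemize}
\item[(a)] $x$ is defined over $F^{\mathrm h}$, $r=0$, and the leading terms of
the elements of $\SSS$ of least value have no common $\kappa$-rational zero of
multiplicity $>m$.
\item[(b)] $x$ is defined over $F^{\mathrm h}$ or over an unramified quadratic
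extension of it, $0<r<1$, and the concave function
$\rho\mapsto\nu_{x,\rho}(\SSS)$ attains its maximum at $r$.
\end{itemize}

Suppose first that $Q\simeq\PP^1$ over $F^{\mathrm h}$. The integers
$\nu_{x,0}(\SSS)$ are bounded above by Lemma \ref{disc}. Take $x$ for which this
integer is maximal. If (a) fails, move the common zero to $x=0$ by a change of
coordinate over the valuation ring. Then the function in (b) is strictly
increasing at $0$, and its value at $1$ does not exceed its value at $0$. So we
get (b).

Suppose now that $Q$ has no point over $F^{\mathrm h}$. By Tsen's theorem and
Hensel's lemma $Q$ does not have good reduction. So, for a suitable $\pi$, it is
given over $F$ by $X_1^2-aX_2^2=\pi X_0^2$, where $a$ is a unit which is not a
square in $\kappa$. Put $x=(X_1+\sqrt a\,X_2)/X_0$. Its conjugate is $\pi/x$, so
$\nu_{x,\rho}(\SSS)=\nu_{x,1-\rho}(\SSS)$. Thus (b) holds with $r=1/2$.

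In both cases $\nu_E$ is split by a basis of $W$ defined over $F$. In the first
case we take one close to the standard basis. In the second we take
$\sqrt a\,\partial$, $(x-\pi/x)\partial$, $\sqrt a\,(x+\pi/x)\partial$. So $\nu_E$
restricts to a norm on $W$, and any basis splitting this norm splits $\nu_E$ over
$\bar F$. Put
\[
b_E:=\ord_E\theta-\tfrac1m\,\nu_E(\SSS),\qquad G:=K_{Z'}-\sum_Eb_EE .
\]
Then $m\ord_EG=\nu_E(\SSS)$ and $G\cdot E=d(E)-\Lambda\cdot E$. By Lemma
\ref{disc} there is a divisor $S$ with $a(S,X)=b_E$ in case (a), and with
$a(S,X)\le b_E+1/2$ in case (b). It remains to estimate $G\cdot E$.
\end{de}

\begin{de}{\bf Frames.}\label{frame}
At a non-exceptional curve $P$ we use the norm defined by $\LL_P$. For a closed
point $z\in Z'$ take $w_i$ and $D_i$ as in Lemma \ref{split}. Choose roots
$t_i,t\in\bar F$ of elements of $F$ whose divisors near $z$ are $D_i$ and $mG$.
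Put $e_i:=w_i/t_i$ and let $B$ be the normalization of $\OO_{Z',z}$ in
$F(t,t_0,t_1,t_2)$. We call these data a \emph{frame} at $z$.

Lemma \ref{ext} applies to the basis $e_i$ and to $s/t$ for every $s\in\SSS$. At
primes over non-exceptional curves this is Lemma \ref{codim1}. At primes over an
exceptional curve we may check it over the valuation ring of $\bar F$, by
faithful flatness. There the $e_i$ span the same lattice as the standard basis
for the coordinate $\pi^{-r}x$, and $\nu_E(s/t)\ge0$.

Each $a_{ij}$, as well as $\Delta$, is the product of an element of $F$ and a
Laurent monomial in the $t_i$. Frames are defined in the same way when $Z'=Z$
and $o$ is toric; then $G=K_Z$.
\end{de}

\begin{de}{\bf Reduction along $E$.}\label{reduction}
Extend $v$ to $\bar F$, with residue field $\bar\kappa$, and fix compatible powers
$\pi^\lambda$, $\lambda\in\QQ$. Let $\bar R$ be the ring \ref{conics} for the
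projective line over $\bar\kappa$ whose coordinate $\bar x$ is the reduction of
$\pi^{-r}x$. For $0\neq s\in R_j\otimes\bar F$ let $\bar s\in\bar R_j$ be the
reduction of $\pi^{-\nu_E(s)}s$. In case (a), if $s$ is defined over $F$, then
$\bar s$ is defined over $\kappa$. Put
\[
\bar\SSS:=\{\bar s\mid s\in\SSS,\ \nu_E(s)=\nu_E(\SSS)\}.
\]
For a $\QQ$-divisor $D$ and a closed point $z\in E$ put
\[
D_z:=\bigl((D-\ord_ED\cdot\dv\pi)\cdot E\bigr)_z .
\]
Then $\sum_zG_z=G\cdot E$. Below $\ord$ denotes an arbitrary extension of
$\ord_z$ to $\bar\kappa$. We use the product formula in the following form: if
$\varphi\in\bar\kappa^*$ satisfies $\ord\varphi\ge\gamma_z$ for all $z$ and all
extensions, where almost all $\gamma_z$ vanish, then $\sum\gamma_z\le0$.
\end{de}

\begin{lemma}\label{local}
For every $z\in E$ and every extension $\ord$ there is a Gauss valuation
$\nu_z=\nu_{x_z,r_z}$ of $\bar R$ over $\ord$ such that
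$\nu_z(\bar\SSS)\ge mG_z$. In case \textup{(a)}, $x_z$ is defined over $\kappa$,
and $n_zr_z\in\ZZ$ if $n_z<\infty$. In case \textup{(b)}, $x_z=\bar x$.
\end{lemma}

\begin{proof}
Take a frame at $z$ and apply Lemma \ref{ext}(i) to the composite of $v$ and
$\ord$. Since $v(\Delta)=0$, we have $v(c)=0$. So each element of $\bar\SSS$ is
the product of a scalar of order $mG_z$ and a form in the $\bar e_i/\bar c$ with
integral coefficients. The structure constants of the basis $\bar e_i/\bar c$ are
integral, and by \eqref{gram} so are its scalar products. Hence the vectors
$\bar w_i$ and the numbers $\rho_i:=(D_i)_z+\ord\bar c$ satisfy the hypothesis of
Lemma \ref{dom}, and it suffices to find $\nu_z$ with
$\nu_z(\bar w_i)\ge\rho_i$.

In case (a) apply Lemma \ref{dom}(i) over $\kappa$. If $n_z<\infty$, then the
$D_i$ are integral divisors and so $n_z\rho_i\in\ZZ$. In case (b) we have
$r\notin\ZZ$. Therefore $\bar w_i$ is a multiple of $\partial$ if
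$\nu_E(w_i)\in\ZZ$, and is a combination of $\bar x\partial$ and
$\bar x^{-1}\partial$ otherwise. Apply Lemma \ref{dom}(ii).
\end{proof}

\begin{de}{\bf Case (b).}
By the maximality of $r$, the elements of $\bar\SSS$ contain non-zero terms
$c_1\bar x^{i}\partial^m$ and $c_2\bar x^{-j}\partial^m$ with $i,j\ge0$. Lemma
\ref{local} gives
\[
\ord c_1+ir_z\ge mG_z,\qquad\ord c_2-jr_z\ge mG_z .
\]
Apply the product formula to $c_1^jc_2^i$, or to $c_1$ if $i=0$. We get
$G\cdot E\le0$. So $E$ is tame.
\end{de}

\begin{de}{\bf Case (a).}\label{case-a}
There is a product $h\in\bar R_M$ of elements of $\bar\SSS$ which has no
$\kappa$-rational zero of multiplicity $>M$. Indeed, if no element of $\bar\SSS$
will do, then two of them, $\bar s_1$ and $\bar s_2$, have zeros of multiplicities
$m+j_1>m$ and $m+j_2>m$ at distinct rational points. Take
$h=\bar s_1^{j_2}\bar s_2^{j_1}$. We have $\nu_z(h)\ge MG_z$.

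Let $V$ be the space \ref{conics} for $\PP^1_\kappa$. Factor $h$ over
$\bar\kappa$ as
\[
h=c_0\,\ell^{2j}\prod_{i=1}^{M-j}\ell_i\ell_i',\qquad
I:=c_0\prod_{i=1}^{M-j}(\ell_i\wedge\ell_i')\ne0 .
\]
If all zeros of $h$ have multiplicity $\le M$, they can be paired in this way
with $j=0$. Otherwise $\ell$ is the unique factor of multiplicity $M+j>M$, and we
take all $\ell'_i=\ell$. By \eqref{wedge},
\begin{equation}\label{pairs}
MG_z\le\ord I+j\,\nu_z(\ell^2).
\end{equation}
If $j=0$, then $G\cdot E\le0$ by the product formula, and $E$ is tame.

Let $j>0$. The zero of $\ell$ is fixed by $\operatorname{Aut}(\bar\kappa/\kappa)$
and is not $\kappa$-rational. So $p>0$, and we may normalize
$\ell=y_1-\xi y_2$, where $\xi$ is purely inseparable of degree $q\ge p$ over
$\kappa$. What follows is an orbifold version of the usual bound for the
instability of a Frobenius pull-back (cf.\ \cite{LS}).

In any unimodular basis of $V$ we can write
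$\ell=\alpha^{1/q}y_1'+\beta^{1/q}y_2'$ with $\alpha,\beta\in\kappa^*$. The
rational $1$-form
\[
\omega:=\alpha\,d\beta-\beta\,d\alpha
\]
on $E$ does not depend on the basis, because $(\alpha,\beta)$ is transformed by a
unimodular matrix of $q$-th powers. Since $\xi^q$ is not a $p$-th power in
$\kappa$, we have $\omega=-d(\xi^q)\ne0$. Put $\delta_z:=1$ if $n_z=\infty$ or
$p\mid n_z$, and $\delta_z:=1-1/n_z$ otherwise. We claim that
\begin{equation}\label{wronskian}
q\,\nu_z(\ell^2)\le\ord_z\omega+\delta_z .
\end{equation}

Rescaling $x_z$ changes $r_z$ by an integer, so we may assume that
$x_z=y_1'/y_2'$. The left hand side of \eqref{wronskian} is
$\min(2\ord\alpha+qr_z,\ 2\ord\beta-qr_z)$. By symmetry we may assume that it
is the first of these numbers, that is, $\ord(\beta/\alpha)\ge qr_z$. As
$\omega=\alpha^2d(\beta/\alpha)$, we have to show that
$\ord_zd(\beta/\alpha)\ge qr_z-\delta_z$. This is clear if $\delta_z=1$. So let
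$n_z$ be finite and prime to $p$. If $qr_z\notin\ZZ$, then
$\ord(\beta/\alpha)\ge qr_z+1/n_z$, which suffices. If $qr_z\in\ZZ$, then
$r_z\in\ZZ$. Hence $p$ divides $qr_z$ and $\ord_zd(\beta/\alpha)\ge qr_z$. This
proves \eqref{wronskian}.

Now $\deg\omega+\sum\delta_z=\delta(E)$. So \eqref{pairs}, \eqref{wronskian}
and the product formula give $M\,G\cdot E\le j\,\delta(E)/q$. Since $j\le M$,
either $G\cdot E\le0$ or
\begin{equation}\label{wild}
0<G\cdot E\le\delta(E)/q\le\delta(E)/p .
\end{equation}
This completes the proof of Theorem \ref{tech}.\qed
\end{de}

\section{Case where $Z$ is log terminal}\label{sec-klt}

In this section we prove the conclusions of Theorems \ref{main}(i) and
\ref{main-can}, for all $p\ne2$, under the assumption that $Z$ is log terminal.
The dual graph of the minimal resolution is then a chain or a star with three
arms \cite[\S3.3]{Kol13}.

\begin{lemma}\label{toric-est}
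Suppose we are given a frame at a toric point $z\in Z'$ of index $n$ such that
the $D_i$ are integral divisors. For every exceptional curve $C$ over $z$ there is
an exceptional divisor $S$ over $X$ with
\[
a(S,X)\le a(C,Z')+\ord_C(K_{Z'}-G)+\lfloor n/2\rfloor/n .
\]
\end{lemma}

\begin{proof}
Extend $v=\ord_C$ to $\bar F$ and take $c$ as in Lemma \ref{ext}(i). Apply Lemma
\ref{dom}(i) over $F^{\mathrm{sh}}$ to the $w_i$ and
$\rho_i=v(t_ic)\in\frac1n\ZZ$. We get $r\in\frac1n\ZZ$ and $x$ with
$\nu_{x,r}(e_i/c)\ge0$. Hence $\nu_{x,r}(\SSS)\ge v(t)=m\ord_CG$. Now use Lemma
\ref{disc}.
\end{proof}

\begin{de}{\bf Subcase of a chain.}
Then $o$ is toric, of index $n$ say. Apply Lemma \ref{toric-est} with $Z'=Z$ to
the curves $C_i$ of the minimal resolution. We get $a(C_i,Z)\ge-1/2$, and so all
discrepancies of $Z$ are $\ge-1/2$.

Suppose that $C_i^2\le-3$ for some $i$. Let $n_1$ and $n_2$ be the determinants
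of the chains on the two sides of $C_i$ (an empty chain has determinant $1$).
Then $a(C_i,Z)+1=(n_1+n_2)/n$. Expanding the determinant $n$ along $C_i$ we get
\[
n\ge3n_1n_2-(n_1-1)n_2-n_1(n_2-1)=n_1n_2+n_1+n_2\ge2(n_1+n_2)-1 .
\]
So $n_1+n_2\le\lceil n/2\rceil$, and Lemma \ref{toric-est} gives $a(S,X)\le0$.
Therefore, if $X$ is terminal, all the $C_i$ are $(-2)$-curves.
\end{de}

\begin{de}{\bf Subcase of a star.}
Let $Z'$ be obtained from the minimal resolution by contracting the arms. Then
$\Xi=E$ is the central curve. Put $e:=-E^2$, $d:=d(E)$ and $N:=-e/d$, so that
$a(E,Z)+1=1/N$. The number $e$ is an integer minus a sum of three reduced
fractions whose denominators are the indices $n_z$. So $N$ is a positive integer,
and we have the following possibilities.
\begin{center}
\begin{tabular}{c|c|c|c}
indices&$d$&$N$&cases with $\delta(E)>0$\\
\hline
$(2,2,n)$&$-1/n$&&none\\
$(2,3,3)$&$-1/6$&odd&$p=3$, $\delta=1/2$\\
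$(2,3,4)$&$-1/12$&odd&$p=3$, $\delta=1/4$\\
$(2,3,5)$&$-1/30$&prime to $30$&$p=3$, $\delta=3/10$;\quad $p=5$, $\delta=1/6$
\end{tabular}
\end{center}

If $E$ is wild, then $b_E\ge0$ and $(1+b_E)N\le1+\delta/(p|d|)$. In the four cases
listed the right hand side equals $2$, $2$, $4$, $2$. Hence $N=1$. If $E$ is
tame, then $(1+b_E)N\le1$. Here $b_E\ge-1/2$, with strict inequality if $X$ is
terminal. So $N\le2$, and $N=1$ if $X$ is terminal.

If $N=1$, then $a(E,Z)=0$. Discrepancies on the minimal resolution are either all
zero or all negative, so $Z$ is Du Val.

If $N=2$, the indices are $(2,2,n)$. On the minimal resolution the numbers
$A(C):=a(C,Z)+1$ satisfy
\[
-C^2\cdot A(C)=2+\sum_{C'\text{ adjacent to }C}(A(C')-1).
\]
We have $A=1/2$ on the central curve, hence $A=3/4$ on the two short arms and
$A\ge1/2$ on the first curve of the third arm. Along that arm $A$ is then
non-decreasing. So all discrepancies of $Z$ are $\ge-1/2$.
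\end{de}

\section{Case where $Z$ is not log terminal}\label{sec-nonklt}

\begin{de}\label{dltmodel}
Assume that $Z$ is not log terminal; we do not assume that $K_Z$ is
$\QQ$-Cartier. Start from a log resolution with its reduced exceptional divisor
and run the log minimal model program over $Z$ \cite{Tan18}. We get a dlt pair
$(Z',\Xi)$ as in \ref{dlt} with $d(E)\ge0$ for all components $E$. By our
assumption $\Xi\ne0$.
\end{de}

\begin{lemma}\label{nonklt}
We have $p=3$, and $\Xi=E\simeq\PP^1$ is irreducible and wild. The surface $Z'$
has three singular points. Their indices are $(2,3,n)$ with $n\ge6$, or $(3,3,n)$
with $n\ge3$.
\end{lemma}

\begin{proof}
All coefficients of $\Lambda$ are $\ge1/2$. By negative definiteness
$\Lambda\cdot E<0$ for some component $E$. Since $d(E)\ge0$, this component is
wild and $p\,d(E)<\delta(E)$. Put $n_z':=(p-1)n_z/p$ if $n_z$ is finite and
divisible by $p$, and $n'_z:=n_z$ otherwise. Then the last inequality reads
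\[
2g(E)-2+\sum\Bigl(1-\frac1{n_z'}\Bigr)<0 .
\]
So $g(E)=0$ and there are at most three points with $n_z>1$. If there were at
most two, then $d(E)\ge0$ would force two points with $n_z=\infty$, and the left
hand side would vanish. So there are three. The triple $(n_z')$ is finite and is
one of $(2,2,*)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$. In particular, $E$ meets no
other component of $\Xi$, so $\Xi=E$. Since $d(E)\ge0$, the triple $(n_z)$ is not
in this list.

Let $p\ge5$. If $n'_z\ne n_z$, then $n_z'$ is even and $\ge4$, and $n_z'=4$ only
for $n_z=5$. Hence $(n_z)$ is in the list, a contradiction. So $p=3$. Then no
$n_z'$ equals $3$, and $(n_z')=(2,2,*)$. Thus two of the $n_z$ belong to
$\{2,3\}$, and the condition $d(E)\ge0$ leaves the two stated possibilities.
\end{proof}

Together with \S\ref{sec-klt} this proves Theorem \ref{main-can}, and Theorem
\ref{main}(i) for $p\ne3$.

\section{Case $p=3$}\label{sec-3}

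In this section $X$ is terminal and we are in the situation of Lemma
\ref{nonklt}. We derive a contradiction.

\begin{de}\label{numerics}
Put $N=6$ for the indices $(2,3,n)$ and $N=3$ for $(3,3,n)$. Let $z$ be the third
singular point, of index $n$, with branches $E$, $E'$. Put $e:=-E^2$ and
$b:=b_E>0$. We have
\[
d(E)=\frac1N-\frac1n,\qquad
\delta(E)=\begin{cases}3/N&\text{if $3\mid n$,}\\ 3/N-1/n&\text{otherwise.}\end{cases}
\]
Since $E$ is wild, we are in the situation of \ref{case-a} with $j>0$, and we keep
its notation. By \eqref{wild},
\[
G\cdot E=d(E)+(1+b)e\le\delta(E)/q .
\]
The number $e$ is a positive multiple of $1/\operatorname{lcm}(N,n)$. The above
inequality gives $e<1/n$, so $n>N$. Further,
\[
d(E)+e\ge\frac{n-N+1}{Nn}\ge\frac{\delta(E)}9 ,
\]
where we use $n\ge N+1$ if $3\nmid n$ and $n\ge N+3$ if $3\mid n$. Therefore
$q=3$.
\end{de}

\begin{de}\label{adapted}
Since $d(\xi^3)\ne0$, after subtracting an element of $\kappa$ from $\xi$ we may
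assume that $\ord_z\xi^3$ is prime to $3$. This amounts to a unimodular change of
the basis $y_1,y_2$. Put $\rho:=\ord\xi\in\frac13\ZZ\setminus\ZZ$, so that
$3\rho=\ord_z\omega+1$. Let $x:=y_1/y_2$, and let $\nu:=\nu_{x,\rho}$ on $\bar R$.

Let $w\ne0$ be a vector field defined over $\kappa$. The values of its terms in
$\partial$, $x\partial$, $x^{-1}\partial$ are distinct modulo $\ZZ$. So $w$ has a
single leading term, and
\begin{equation}\label{value}
\nu(w)\in\tfrac13\ZZ,\qquad \ord\langle w,\ell^2\rangle=\nu(w)+\rho .
\end{equation}

Take a frame at $z$. The $D_i$ are integral and $E'$ generates the local class
group, so we may assume that $D_i=m_iE'$ with $m_i\in\ZZ$. Put
\[
\lambda_i:=\nu(\bar e_i)=\nu(\bar w_i)-m_i/n .
\]
We may also assume that the leading terms of $\bar w_0$, $\bar w_1$, $\bar w_2$ are
multiples of $\partial$, $x\partial$, $x^{-1}\partial$, respectively. Indeed,
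suppose that $\bar w_i$ and $\bar w_{i'}$ have proportional leading terms and
$\lambda_i\ge\lambda_{i'}$. A local equation of $nE'$ restricts to a uniformizer
of $E$ at $z$. Let $\varphi$ be its power with exponent
$\nu(\bar w_i)-\nu(\bar w_{i'})$, multiplied by a suitable unit. Then
$\dv\varphi\ge D_i-D_{i'}$. Replacing $w_i$ by $w_i-\varphi w_{i'}$ gives a new
frame in which $\lambda_i$ has increased by at least $1/3$. The process stops,
because $\sum\lambda_i\le\ord\bar\Delta$ and $\Delta$ does not change.

Comparing the leading terms of the brackets we now get
\[
\alpha:=\ord\bar a_{00}=\lambda_1+\lambda_2-\lambda_0,\qquad
\ord\bar a_{12}=\lambda_0,\qquad
\ord\bar\Delta=\lambda_0+\lambda_1+\lambda_2 .
\]
In particular, $\alpha$ and $\lambda_0$ are non-negative multiples of $1/n$. Put
\[
\lambda:=\tfrac12\sum\lambda_i-\min\lambda_i
=\tfrac12\max\bigl(\alpha,\ \lambda_0+|\lambda_1-\lambda_2|\bigr).
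\]
\end{de}

\begin{claim}\label{gain}
$(1+b)e\le1/n-\lambda$.
\end{claim}

\begin{proof}
Let $\psi$ be the function of \ref{gauss} for $\ord$ and the basis $\bar e_i$. By
\eqref{value} we have $\psi(\ell)=\rho-\lambda$. Apply Lemma \ref{ext}(ii) to
$s/t$ for $s\in\SSS$ of least value, and reduce along $E$. By Gauss' lemma, the
sum of the values of $\psi$ on the linear factors of $\bar s$ is $\ge2mG_z$.
Therefore
\[
2\ord c_0+2j\,\psi(\ell)+\sum\bigl(\psi(\ell_i)+\psi(\ell_i')\bigr)\ge2MG_z .
\]
By \eqref{wedge-psi} this implies
\[
MG_z\le\ord I+j\Bigl(\frac{\ord_z\omega+1}3-\lambda\Bigr).
\]
Use this at $z$, and use \eqref{pairs} and \eqref{wronskian} at the other points
of $E$. The product formula gives $M\,G\cdot E\le j(1/N-\lambda)$. Since
$G\cdot E>0$ and $j\le M$, we get $d(E)+(1+b)e\le1/N-\lambda$.
\end{proof}

\begin{claim}\label{unit}
The element $a_{00}$ is a unit of $B$, and
$\lambda=\max(|\lambda_1|,|\lambda_2|)$.
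\end{claim}

\begin{proof}
We have $e\ge1/(6n)$, and $e\ge1/(2n)$ if $3\mid n$. Since $b>0$, Claim \ref{gain}
gives $\lambda<5/(6n)$, and $\lambda<1/(2n)$ if $3\mid n$. So
$\alpha,\lambda_0\in\{0,1/n\}$. Suppose that $\alpha=1/n$. Then $3\nmid n$.

If $\lambda_0=1/n$, then $\lambda_1+\lambda_2=2/n$. Since
$n\lambda_1\in n\rho+\ZZ$, we get $|\lambda_1-\lambda_2|\ge2/(3n)$. Hence
$\lambda\ge5/(6n)$, a contradiction.

If $\lambda_0=0$, then $n\mid m_0$, so we may take $e_0=w_0\in W$. Then
$\langle w_0,w_0\rangle$ is a unit of $\OO_{Z',z}$. On the other hand,
$\ord\bar\Delta=1/n>0$. So $\Delta$ vanishes along some non-exceptional curve
$P\ni z$. By \ref{setup} every unit on $P$ is a square. This contradicts Lemma
\ref{codim1}(iii).

Thus $\alpha=0$. A power of $a_{00}$ lies in $\OO_{Z',z}$ and does not vanish at
$z$, so $a_{00}$ is a unit. Finally, $\lambda_1+\lambda_2=\lambda_0\ge0$, which
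gives the formula for $\lambda$.
\end{proof}

\begin{de}
If $D=iE+i'E'$ is Cartier at $z$, then $ND$ is Cartier along $E$, so
$ND\cdot E=Ni'/n-Nie$ is an integer. Hence the linear form
\[
E'\longmapsto1-N/n,\qquad E\longmapsto Ne
\]
is integral on $M_0$. By \ref{toric} it equals $l\ord_C$ for a curve $C$ over $z$
and an integer $l\ge1$. Since $K_{Z'}-G=bE$, Claim \ref{gain} gives
\begin{equation}\label{atC}
1+a(C,Z')+\ord_C(K_{Z'}-G)=\frac{1-N/n+(1+b)Ne}l\le\frac{1-N\lambda}l .
\end{equation}
As $X$ is terminal, the left hand side is $>1/2$ by Lemma \ref{toric-est}.
Therefore $l=1$ and $N\lambda<1/2$.

Extend $\ord_C$ to a valuation $v'$ of $\bar F$. By \eqref{value},
\[
v'(t_i)=m_i(1-N/n)\equiv N\lambda_i\pmod\ZZ .
\]
So, multiplying $w_1$ and $w_2$ by elements of $F$, we get vectors
$w_i'=t_i'e_i\in W$ with $v'(t_i')=N\lambda_i>-1/2$ for $i=1,2$. Their scalar
products lie in $F$ and have value $>-1$, so they are $v'$-integral. By Lemma
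\ref{dom}(i) there is a Gauss valuation $\nu'=\nu_{x',r}$ over the strict
henselization at $C$ with $r\in\ZZ$ and $\nu'(w_1'),\nu'(w_2')\ge0$.

Thus $\nu'(e_1),\nu'(e_2)\ge-N\lambda$. Since $\Theta=0$ in $R$ and $a_{00}$ is a
unit, also $\nu'(e_0)\ge-N\lambda$. By Lemma \ref{ext}(i) with $c=a_{00}$,
\[
\nu'(\SSS)\ge m(\ord_CG-N\lambda).
\]
Now Lemma \ref{disc} and \eqref{atC} give an exceptional divisor $S$ with
$a(S,X)\le0$. This contradiction completes the proof of Theorem \ref{main}(i).
\qed
\end{de}

\section{Case where $Z$ is of type $\mathrm D$ or $\mathrm E$}\label{sec-DE}

\begin{de}
We prove Theorem \ref{main}(ii). Suppose that $X$ is terminal, $\OO_Z$ contains a
field, and $Z$ is of type $\mathrm D$, or of type $\mathrm E_6$ or $\mathrm E_7$
with $p\ne3$, or of type $\mathrm E_8$ with $p\neq3,5$. Then $\OO_Z=B^\Gamma$,
where $B=k[[u,t]]$ and $\Gamma\subset\mathrm{SL}_2$ is the corresponding linearly
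reductive binary polyhedral group scheme, acting freely outside of the origin
\cite{Has}, \cite[\S11]{LMM}.

After conjugation $\Gamma$ contains the subgroup $\Gamma_1$ generated by the
diagonal $\muu_{2n}$, $n\ge2$, and by $\iota:(u,t)\mapsto(t,-u)$. Here
$\Gamma_1=\Gamma$ in type $\mathrm D$, and $n=2$ in type $\mathrm E$. Put
$H:=\muu_{2n}$ in type $\mathrm D$ and $H:=\muu_2$ in type $\mathrm E$. Then
$Z^\sharp:=\Spec B^H$ is of type $\mathrm A$. It is a Galois cover of $Z$ with
group $\Gamma/H$, \'etale outside of $o$. We call an element \emph{even} or
\emph{odd} according to the action of $-1\in\Gamma$.

Let $\theta$ be a generator of $\omega_Z$. The reflexive hull of
$B\otimes\bigcap_P\LL_P$ is a free $\Gamma$-equivariant $B$-module. By linear
reductivity it has a basis $e_0,e_1,e_2$ which spans a $\Gamma$-stable
$k$-subspace $U$ and consists of $\muu_{2n}$-eigenvectors. By Lemma \ref{codim1},
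Lemma \ref{ext} applies to this basis and to every $s\in\SSS$.
\end{de}

\begin{de}\label{two-val}
We use the monomial valuation $v_1$ with weights $(1/2,1/2)$ and, if $n\ge3$, the
monomial valuation $v_2$ with weights $(1/n,1-1/n)$. Both are given by
$(-2)$-curves over $Z^\sharp$. Both have trivial inertia in $\Gamma/H$: this group
acts faithfully on the residue field of the first, and it moves the second. So
each of them restricts on $F$ to $\ord_C$ for a curve $C$ with $\ord_C\theta=0$,
and the function field of $Z^\sharp$ embeds into the corresponding
$F^{\mathrm{sh}}$. By Lemma \ref{disc}, every Gauss valuation over
$F^{\mathrm{sh}}$ satisfies
\begin{equation}\label{term}
\nu_{x,r}(\SSS)<m\dist(r,\ZZ).
\end{equation}

An $H$-semi-invariant vector field becomes invariant, hence defined over
$F^{\mathrm{sh}}$, after multiplication by a power of $u$. So Lemma \ref{dom}(i)
has the following consequence. Let $v=v_1$ or $v_2$, and let $g_0,g_1,g_2$ be
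$H$-semi-invariant vector fields with $v(\langle g_i,g_j\rangle)\ge2\rho$. Then
there is a Gauss valuation over $F^{\mathrm{sh}}$ with $\nu_{x,r}(g_i)\ge\rho$.
For $\rho=0$ we may take $r\in\ZZ$ in two cases: if $v=v_1$ and the $g_i$ are
even, and if $v=v_2$ and their $H$-weights are divisible by $n$.
\end{de}

Let $l$ be the least multiplicity of the series $a_{ij}\in B$.

\begin{claim}\label{mult}
$l\le1$.
\end{claim}

\begin{proof}
Use $v=v_1$. The basis $e_i^*$ dual to $e_i$ satisfies
$\langle e_i^*,e_j^*\rangle=2a_{ij}/\Delta$. So there is a Gauss valuation $\nu$
with $\nu(e_i^*)\ge l/4-v(\Delta)/2$. Since
$\ell^2=\sum\langle e_i,\ell^2\rangle e_i^*$, we get
$\nu(\ell^2)\ge\psi(\ell)+l/4$ for every $\ell$. By Lemma \ref{ext}(ii) and Gauss'
lemma, $\nu(\SSS)\ge ml/4$. Now apply \eqref{term}.
\end{proof}

Put $e_i':=e_i/u^l$. The structure constants $a_{ij}'=a_{ij}/u^l$ of this basis are
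$v_1$-integral, and one of them is a $v_1$-unit.

\begin{claim}\label{parity}
After renumbering, $e_0'$ is even and $e_1'$, $e_2'$ are odd. Moreover, $a_{00}'$
and at least one of $a_{11}'$, $a_{12}'$, $a_{22}'$ are $v_1$-units.
\end{claim}

\begin{proof}
There are no integers $k_i\ge0$ such that the vectors $e_i'/u^{k_i}$ are even and
have $v_1$-integral structure constants. Otherwise \ref{two-val} and Lemma
\ref{ext}(i) would give $\nu_{x,r}(\SSS)\ge0$ with $r\in\ZZ$, contrary to
\eqref{term}. The structure constants in question are
$a'_{ij}u^{k_i+k_j-k_0-k_1-k_2}$. Note that $v_1$ takes values in $\ZZ$ on even
functions and in $\frac12+\ZZ$ on odd ones.

Taking $(k_i)=(0,0,0)$ we see that the $e_i'$ are not all even. They are not all
odd, since then all the $a'_{ij}$ would be odd. If only $e_0'$ is odd, then
$a_{11}'$, $a_{12}'$, $a'_{22}$ are odd and we could take $(k_i)=(1,0,0)$. So the
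parities are as stated. Then $a_{01}'$ and $a_{02}'$ are odd and the other
constants are even. If $a'_{00}$ is not a unit, we could take $(k_i)=(0,1,1)$. If
none of $a_{11}'$, $a_{12}'$, $a_{22}'$ is a unit, we could take $(k_i)=(2,1,1)$.
\end{proof}

\begin{de}
The spaces $ke_0$ and $U':=ke_1+ke_2$ are the eigenspaces of $-1$ on $U$, so they
are $\Gamma$-stable. Hence $a_{00}$ is a $\Gamma$-semi-invariant. By Claim
\ref{parity} its multiplicity is $l$. There is no semi-invariant linear form, so
$l=0$ by Claim \ref{mult}.

Reducing the $a_{ij}$ modulo $(u,t)$ we get a $\Gamma$-invariant Lie bracket on
$U$. By Claim \ref{parity}, $[e_1,e_2]$ is a non-zero multiple of $e_0$, and
$\operatorname{ad}e_0$ is a non-zero traceless endomorphism of $U'$. The weights of
$\muu_{2n}$ on $U'$ are odd, and $\iota$ changes their signs.

Suppose that one of these weights differs from its negative. Then $\iota$
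interchanges the two weight lines, so $U'$ is an irreducible representation of
$\Gamma_1$. Its determinant is trivial because $\iota^2=-1$ on $U'$. Hence $e_0$ is
$\Gamma_1$-invariant and $\operatorname{ad}e_0$ is a scalar on $U'$. Being
traceless it is zero, a contradiction.

So both weights are equal to $n$. Then $n\ge3$ is odd, we are in type
$\mathrm D$, and the weights of $U$ are $(0,n,n)$. Apply \ref{two-val} to $v_2$ and
$g_i=e_i$. Since $a_{00}$ is a unit, Lemma \ref{ext}(i) gives
$\nu_{x,r}(\SSS)\ge0$ with $r\in\ZZ$. This contradicts \eqref{term} and completes
the proof of Theorem \ref{main}.\qed
\end{de}

\section{Appendix: examples in characteristics $2$, $3$ and $5$}

We prove Theorem \ref{main-ex}. The total spaces are modeled on the wild quotient
singularities of Totaro \cite{Tot19,Tot24} and on their
$\boldsymbol\alpha_p$-analogues studied by Posva \cite{Pos}.

\begin{de}{\bf Construction.}
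Let $k$ be algebraically closed of characteristic $p>0$. Let $D_0$ be a vector
field on $\mathbb A^2_{x,y}$ which vanishes only at the origin and satisfies
$D_0^p=0$. On $Y=\PP^1_t\times\mathbb A^2$ put $D:=t^2\partial_t+D_0$. Then
$D^p=0$, and $D$ vanishes only at the point $t=x=y=0$. Consider the induced
morphism
\[
f:X:=Y/D\longrightarrow Z:=\mathbb A^2/D_0 .
\]
The quotient maps are finite and purely inseparable. So $X$ and $Z$ are
$\QQ$-factorial, the fibers of $f$ are irreducible curves, and $\rho(X/Z)=1$. The
threefold $X$ is smooth outside of one point.

By the formula of Rudakov and Shafarevich \cite{RS}, $K_Y$ is the pull-back of
$K_X$. So $f$ is a conic contraction. The same formula shows that for a divisor
$S$ over $Y$ and the corresponding divisor $S'$ over $X$,
\begin{equation}\label{RS}
\varepsilon\,a(S',X)=a(S,Y)-(p-1)\ord_SD .
\end{equation}
Here $\varepsilon=1$ if the saturation of $D$ is tangent to $S$, and
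$\varepsilon=p$ otherwise. The analogous formula holds for $Z$.
\end{de}

\begin{de}{\bf Example.}
Let $p=2$ and $D_0=x^{2N}\partial_x+y^{2N}\partial_y$ with $N\ge2$. By \eqref{RS},
the blowup of the origin gives a divisor of discrepancy $2-2N$ over $Z$. So $Z$ is
not log canonical.

Let $S$ be a divisor over the zero of $D$. Put $v:=\ord_S$, $\tau:=v(t)$ and
$j:=\ord_SD$. For every function $\varphi$ we have
$v(D\varphi)\ge v(\varphi)+j-1$, and $v(D\varphi)\ge j$ if $v(\varphi)\ge0$. Taking
$\varphi=t$ we get $j\le\tau+1$. Therefore
\[
a(S,Y)\ge v(txy)-1\ge\tau+1\ge j .
\]
Suppose that equality holds throughout. Then $S$ is a log canonical place of the
divisor $txy=0$, so $v$ is monomial, with weights $(\tau,1,1)$. Hence
$2N-1=v(D(x/y))\ge j=\tau+1$. But then
\[
D(t/x^\tau)=(t/x^\tau)(t-\tau x^{2N-1})
\]
has value $\tau<j$, a contradiction. Thus $a(S,Y)>j$, and $X$ is terminal by
\eqref{RS}. This proves Theorem \ref{main-ex}(i).
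\end{de}

\begin{de}{\bf Example.}
Consider the following three cases.
\begin{center}
\begin{tabular}{c|c|c|c|c}
&$p$&$D_0$&weights of $(t,x,y)$&$Z$\\
\hline
(A)&$3$&$x^2\partial_x+y^2\partial_y$&$(1,1,1)$&not log terminal\\
(B)&$3$&$y\partial_x+x^3\partial_y$&$(1,1,2)$&$\mathrm E_6$\\
(C)&$5$&$y\partial_x+x^2\partial_y$&$(1,2,3)$&$\mathrm E_8$
\end{tabular}
\end{center}
In case (A) the blowup of the origin gives a divisor of discrepancy $-1$ over $Z$.
In case (B) the ring of $Z$ is generated by $x^3$, $y^3$, $y^2+x^4$, with the
relation $z_3^3=z_2^2+z_1^4$. In case (C) it is generated by $x^5$, $y^5$,
$y^2+x^3$, with the relation $z_3^5=z_2^2+z_1^3$.

Let $\tilde Y\to Y$ be the blowup of the zero of $D$ with the indicated weights,
and let $S$ be its exceptional divisor. The field $D$ is homogeneous of degree
$1$. So in each orbifold chart $D=uD_1$, where $u$ is the equation of $S$ and
$D_1$ is tangent to $S$. For example, in the $t$-chart of case (C),
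\[
D_1=t\partial_t+(y_1-2x_1)\partial_{x_1}+(x_1^2-3y_1)\partial_{y_1}.
\]
The zeros of $D_1$ are the points of $S$ at which $D$ is proportional to the
weighted Euler field. They are smooth points of $\tilde Y$. We list them together
with the eigenvalues of the linear part of $D_1$, up to a common factor.
\begin{itemize}
\item[(A)] The seven points with coordinates $0$ or $1$, with eigenvalues
$(1,\pm1,\pm1)$.
\item[(B)] The three points $(1:a:a)$, $a^3=2a$, with eigenvalues $(1,2,1)$, and the
two points $(0:1:a)$, $a^2=2$, with eigenvalues $(1,2,2)$.
\item[(C)] The points $(1:0:0)$, $(1:1:2)$, $(0:1:2)$, with eigenvalues $(1,3,2)$,
$(1,4,1)$, $(1,4,4)$, respectively.
\end{itemize}
A $p$-closed vector field whose linear part is not nilpotent is, up to a unit,
formally diagonal \cite[Th.~2]{RS}. So at the images of these points
$\tilde X:=\tilde Y/D$ has the toric singularities $\frac1p(a_1,a_2,a_3)$ given by
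the eigenvalues. They are canonical in case (A) and terminal in cases (B) and (C).

At the singular points of $\tilde Y$ the field $D_1$ does not vanish. Taking the
quotient replaces the coordinate along $D_1$ by its $p$-th power. This gives a
point $\frac12(1,1,1)$ in case (B), and points $\frac12(1,1,1)$ and
$\frac13(1,2,2)$ in case (C). All other points of $\tilde X$ are smooth.

Finally, \eqref{RS} gives $a(S',X)=0$, $1$, $1$ in cases (A), (B), (C),
respectively. Hence $X$ is canonical in case (A) and terminal in cases (B) and
(C). This proves Theorem \ref{main-ex}(ii) and (iii).\qed
\end{de}

\end{document}
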